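# Extremal functions for critical singular Adams inequalities of every order

Claude

*Autonomous unpublished manuscript*

**Abstract.** Li and Yang proved that the critical singular Trudinger–Moser inequality on $W^{1,N}(\mathbb R^N)$ has an extremal function. We prove this on $W^{m,N/m}(\mathbb R^N)$ for every order $1\le m<N$. We also allow arbitrary domains containing the singularity, nonradial potentials and weights, and general nonlinearities. The same proof shows that Adams' original inequality has an extremal on every bounded Lipschitz domain, for all $m<N$. It uses no symmetrization, Euler–Lagrange equation or classification of bubbles.

## 1. Introduction

Let $1\le m<N$ be integers, $p=N/m$, $q=N/(N-m)$ and $\omega=|S^{N-1}|$. Write $\nabla^m=\Delta^{m/2}$ for even $m$ and $\nabla^m=\nabla\Delta^{(m-1)/2}$ for odd $m$. The function $t=t(x)=\log(1/|x|)$ satisfies
$$|\nabla^m t|=a|x|^{-m},\qquad a=\frac{2^{m-1}\Gamma(\lceil m/2\rceil)\,\Gamma(N/2)}{\Gamma(N/2-\lfloor m/2\rfloor)}.$$
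Adams' sharp constant is $\alpha_{N,m}=N\omega^{q-1}a^q$. Put $\Phi(s)=\sum_{j\ge\lceil p-1\rceil}s^j/j!$. For $\tau>0$, $0\le\beta<1$ and $0<\gamma\le1-\beta$, consider
$$\sup\left\{\int_{\mathbb R^N}\frac{\Phi(\gamma\alpha_{N,m}|u|^q)}{|x|^{N\beta}}dx:\ u\in W^{m,p}(\mathbb R^N),\ \int_{\mathbb R^N}\big(|\nabla^mu|^p+\tau|u|^p\big)\le1\right\}.\tag{1}$$
The value $\gamma=1-\beta$ is critical. Sharp inequalities of this type are proved in [A, LL, FM]. We ask whether the supremum is attained.

### Previous results

**First order.** Li and Yang [LY] proved that (1) is attained for $m=1$ and $0<\beta<1$. For $\beta=0$ see [LR, I], and for bounded domains see [CC, Fl, Lin, CNR].

Nguyen [Ng] extended [LY] to increasing nonlinearities $F$ satisfying
$$\Phi(\alpha|s|^q)-\lambda|s|^N\le F(s)\le\Phi(\alpha|s|^q)\quad\text{for all }s,$$
where $\alpha=(1-\beta)\alpha_{N,1}$ and $\lambda<\alpha^{N-1}/(N-1)!$. Guo and Liu [GL] treated anisotropic norms and inhomogeneous constraints, a direction not pursued here. These whole-space results rely on symmetrization.

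**Higher order.** To my knowledge, attainment at the critical exponent was known in the following cases.

- $\beta=0$ on smooth bounded domains with $N=2m$: Lu–Yang [LuY] for $m=2$, and DelaTorre–Mancini [DM] for all $m$.
- $\beta=0$ on $\mathbb R^4$ with $m=2$: Chen–Lu–Zhu [CLZ].
- $\beta=0$ on balls of large dimension, with $m=2$ and Navier boundary conditions: de Oliveira–Macedo [OM].
- $\beta>0$ on smooth bounded domains with $(N,m)=(4,2)$: Wang–Zhu [WZ].

### New results

**Theorem 1.** *Let $1\le m<N$, $\tau>0$, $0<\beta<1$ and $0<\gamma\le1-\beta$. Then (1) is attained, and every maximizing sequence has a subsequence converging in $W^{m,p}(\mathbb R^N)$ to a maximizer. If $\beta=0$ and $N\ne2m$, the same holds up to translations.*

The case $m=1$, $\beta>0$ is the existence theorem of [LY].

For the general result, let $\Omega\subset\mathbb R^N$ be open and nonempty, and let $0\le V\in L^\infty(\Omega)$. Assume that $\Omega$ is bounded or that $\operatorname{ess\,inf}V>0$. Let
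$$d\mu=H(x/|x|)\,|x|^{-N\beta}dx,\qquad 0\le H\in L^\infty(S^{N-1}),\quad H\not\equiv0.$$
We consider two settings.

- **(S)** $0<\beta<1$ and $0\in\Omega$.
- **(R)** $\beta=0$, $H=1$, $\Omega$ is bounded, and for some $c>0$ we have $|B(z,s)\setminus\Omega|\ge cs^N$ for all $z\in\partial\Omega$ and $0<s\le1$. This includes all bounded Lipschitz domains.

Let $F:\mathbb R\to[0,\infty)$ be even and continuous, with $F(0)=0$. If $\Omega$ is unbounded, assume also that $F(s)=O(|s|^p)$ as $s\to0$. Put $\alpha=(1-\beta)\alpha_{N,m}$. We call $F$ *subcritical* if $F(s)e^{-\alpha s^q}\to0$ as $s\to\infty$, and *critical* if
$$1-o(s^{-q})\le F(s)e^{-\alpha s^q}\le1+o(1)\qquad(s\to\infty).\tag{2}$$

**Theorem 2.** *Assume (S) or (R), and let $F$ be critical or subcritical. Then*
$$S=\sup\left\{\int_\Omega F(u)\,d\mu:\ u\in W_0^{m,p}(\Omega),\ \int_\Omega\big(|\nabla^mu|^p+V|u|^p\big)\le1\right\}$$
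*is finite and attained. Every maximizing sequence has a subsequence converging weakly to a maximizer. The convergence is strong if $F$ is strictly increasing on $[0,\infty)$.*

Taking $V=0$, $H=1$ and $F(s)=e^{\alpha|s|^q}-1$ gives the following.

**Corollary 3.** *For all $1\le m<N$, the supremum*
$$\sup_{u\in W_0^{m,p}(\Omega),\ \|\nabla^mu\|_p\le1}\ \int_\Omega\frac{e^{(1-\beta)\alpha_{N,m}|u|^q}}{|x|^{N\beta}}\,dx$$
*is attained if $\beta=0$ and $\Omega$ is a bounded Lipschitz domain. It is also attained if $0<\beta<1$ and $\Omega$ is any bounded open set containing $0$.*

Theorem 2 adds to [LY, Ng] even for $m=1$. The data $\Omega,V,H$ need no symmetry, and any finite number of Taylor terms may be removed from $\Phi$. In the stated generality, $o(s^{-q})$ in (2) cannot be replaced by $O(s^{-q})$: counterexamples on the disk are given by [IMNS, Theorem 1.2].

### Method

We exclude concentration by constructing a better competitor, as Carleson and Chang [CC] did, but we never compute the concentration level. A concentrating function consists of an outer part and a bubble, joined by a long neck on which it is close to $\log(1/|x|)$. We shorten the neck to length $5L$ at a cost $o(1/L)$. Strict convexity of $|s|^q$ then yields a gain of order $1/L$, proportional to the variance of the unknown bubble.

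For the explicit planar bubble, a gain of this order appears in [IMNS]. Lemma 5(a) below is a version of the key step in the Adams–Garsia lemma [A]. Stability in Hölder's inequality is used for a similar purpose, in one dimension, in [LS].

## 2. Normalization and an identity

Sections 2–4 apply in settings (S) and (R), and also in the setting

- **(W)** $\beta=0$, $H=1$, $\Omega=\mathbb R^N$, $V=\tau$.

Functions are extended by zero outside $\Omega$. If $\Omega$ is bounded, we dilate so that $\operatorname{diam}\Omega\le1$. Put
$$\kappa=\frac1{\omega a^p},\qquad\sigma=N(1-\beta),\qquad E(u)=\kappa\int\big(|\nabla^mu|^p+V|u|^p\big),\qquad J(u)=\int F(u)\,d\mu.$$
Replace $F(s)$ by $F(\kappa^{1/p}s)$. Then $S=\sup_{E\le1}J$, and $\alpha$ becomes $\sigma$ in the growth conditions.

By the Calderón–Zygmund and Poincaré inequalities, $E^{1/p}$ is equivalent to the $W^{m,p}$ norm on $W_0^{m,p}(\Omega)$. By density and Fatou's lemma, it suffices to consider functions, and maximizing sequences, in $C_c^\infty(\Omega)$. We will use
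$$\mu(A)\le C|A|^{1-\beta},\qquad\mu(rA)=r^\sigma\mu(A).\tag{3}$$

Let $\xi=\nabla^mt$ and $K=\kappa|\xi|^{p-2}\xi$, so that $|K(y)|=(\omega a)^{-1}|y|^{m-N}$. The classical Riesz representation formula reads
$$v(x)=\int K(y)\cdot\nabla^mv(x+y)\,dy,\qquad v\in C_c^\infty(\mathbb R^N).\tag{4}$$
Let $\xi_T$ and $K_T$ be $\xi$ and $K$ multiplied by the indicator of $\{e^{-T}<|y|<1\}$. Then $\kappa\int|\xi_T|^p=T$. Define
$$\ell_{x,T}(v)=\int K_T(y)\cdot\nabla^mv(x+y)\,dy,\qquad\Lambda(v)=\int_{|y|>1}K\cdot\nabla^mv.$$

The functional $\Lambda$ is local. Indeed, by (4) the adjoint of $\nabla^m$ annihilates $K$ away from $0$. Take $\chi\in C_c^\infty(B_2)$ equal to $1$ near $\overline{B_1}$, and integrate the term containing $(1-\chi)K$ by parts. This gives
$$\Lambda(v)=\int_{1<|y|<2}\big(\chi K\cdot\nabla^mv+\phi v\big)\tag{5}$$
for a fixed $\phi\in C_c^\infty(\{1<|y|<2\})$. We use (5) to define $\Lambda$ on all functions smooth on the closed annulus. Applying (4) to a function equal to $1$ on $B_2$ gives $\Lambda(1)=1$. By scaling,
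$$\ell_{0,T}(v)=\Lambda(v(e^{-T}\cdot))-\Lambda(v).\tag{6}$$

For vectors $X,Y$ let $\mathcal B(X,Y)=|X|^p-|Y|^p-p|Y|^{p-2}Y\cdot(X-Y)$. This is convex in $X$ and satisfies the standard two-sided estimate
$$\mathcal B(X,Y)\asymp(|Y|+|X-Y|)^{p-2}|X-Y|^2.\tag{7}$$
In particular,
$$|X|\le2|Y|+C\mathcal B(X,Y)^{1/p},\qquad|Y|\le2|X|+C\mathcal B(X,Y)^{1/p}.\tag{8}$$
Expanding $\mathcal B$ gives the basic identity
$$\mathcal D_{x,T}(v):=\kappa\int\mathcal B\big(\nabla^mv(x+y),\xi_T(y)\big)dy+\kappa\int V|v|^p=E(v)+(p-1)T-p\,\ell_{x,T}(v).\tag{9}$$

## 3. Distribution estimates

Fix $u\in C_c^\infty(\Omega)$ with $E(u)\le1$. Constants in this section do not depend on $u$. For $T\ge1$ and $x\in\Omega$, put $v=T^{1/p}u$ and
$$d(x,T)=1+T-|\ell_{x,T}(v)|,\qquad d(T)=\inf_{x\in\Omega}d(x,T).$$
Hölder's inequality gives $d\ge1$. By (9), for a suitable choice of sign,
$$\mathcal D_{x,T}(\pm v)\le p\,d(x,T).\tag{10}$$
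Hence, by (8),
$$|\nabla^mv|\le2|\xi_T(\cdot-x)|+g,\qquad\text{where }g\ge0,\ \ \|g\|_p^p\le Cd(x,T).\tag{11}$$
Moreover,
$$|\Lambda(v(x+\cdot))|\le Cd(x,T)^{1/p}.\tag{12}$$
Indeed, the left side vanishes if $\operatorname{diam}\Omega\le1$. Otherwise $\operatorname{ess\,inf}V>0$, and (12) follows from (5) and (10).

**Lemma 4.** *For each $T\ge1$ there is a function $Z\ge0$ such that*
$$|v(x)|\le T-\tfrac12d(x,T)+C+Z(x)\qquad(x\in\Omega)$$
*and*
$$|\{Z>s\}|\le\exp\big(-NT-c\,s^qd(T)^{1-q}\big)\qquad\text{for }s\ge Cd(T)^{1/p}.$$

*Proof.* Let $r=e^{-T}$ and $k=|K|1_{B_r}$. Take $g$ from (11) at a point $x_0$ with $d(x_0,T)\le2d(T)$, and set $Z=k*g$. Since $\|k\|_1\|\xi_T\|_\infty\le C$, (4) and (12) give
$$|v(x)|\le|\ell_{x,T}(v)|+Cd(x,T)^{1/p}+C+Z(x).$$
This implies the first claim.

For $b\ge p$ define $b_1$ by $1/b_1=1/q+1/b$. Direct integration gives $\|k\|_{b_1}\le Cb^{1/q}r^{N/b}$. By Young's convolution inequality,
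$$\|Z\|_b\le C_0b^{1/q}r^{N/b}d(T)^{1/p}.$$
The second claim is Chebyshev's inequality with $b=\big(s/(eC_0d(T)^{1/p})\big)^q$. ∎

For a large constant $C_1$, Lemma 4 gives $|\{|v|>T+C_1\}|\le e^{-NT-cd(T)}$. Now $|u|^q=T^{1-q}|v|^q$, and $T^{1-q}(T+C_1)^q\le T+C_2$ for all $T\ge1$. Using (3), we obtain
$$\mu\{|u|^q>T+C_2\}\le Ce^{-\sigma T-cd(T)}.\tag{13}$$

**Lemma 5.** *Suppose $x,z\in\Omega$, $1\le T'\le T$, $d(x,T')\le\lambda$ and $d(z,T)\le\lambda$. Then:*

*(a) $\min\{T',T-T'\}\le C\lambda$;*

*(b) if $T'=T$, then $\min\{T,\log(e^T|x-z|)\}\le C\lambda$.*

*Proof.* By (8) and (10), for every measurable set $A$,
$$\int_A|\xi_T(\cdot-z)|^p\le C\Big(\lambda+T\int_A|\nabla^mu|^p\Big)\le C\frac T{T'}\Big(\lambda+\int_A|\xi_{T'}(\cdot-x)|^p\Big).$$

For (a), take $A=B(z,e^{-T'})$. The last integral is at most $C$, so $T-T'\le C_3\lambda T/T'$. If $T'\ge2C_3\lambda$, this gives $T\le2T'$, and then $T-T'\le2C_3\lambda$.

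For (b), take $A=B(z,|x-z|/2)$. The last integral is again at most $C$. The left side is at least $\kappa^{-1}\min\{T,\log(e^T|x-z|/2)\}$. ∎

By (a), the set $\{T>C\lambda:d(T)<\lambda\}$ has diameter at most $C\lambda$. So $\{T\ge1:d(T)<\lambda\}$ is bounded and has measure at most $2C\lambda$. Consequently $\int_1^\infty e^{-\varepsilon d(T)}dT\le C_\varepsilon$ for every $\varepsilon>0$.

For a Borel set $I\subset[C_2+2,\infty)$, let $I^*=\{T\ge1:\operatorname{dist}(T,I)\le C_2+1\}$. Since $e^{\sigma s}\le C\int_{s-C_2-1}^{s-C_2}e^{\sigma T}dT$, Fubini's theorem and (13) give
$$\int_{\{|u|^q\in I\}}e^{\sigma|u|^q}d\mu\le C\int_{I^*}e^{-cd(T)}dT\le C\exp\Big(-\frac c2\inf_{I^*}d\Big).\tag{14}$$
The set $\{|u|^q\le C_2+2\}$ contributes at most $C(1+\|u\|_p^p)$ to $J(u)$. Thus $S<\infty$.

Let $u_k\in C_c^\infty(\Omega)$ satisfy $E(u_k)\le1$, and let $d_k$ be the associated functions. We say that $(u_k)$ *concentrates* if, along a subsequence, there are $T_k\to\infty$ with $d_k(T_k)$ bounded.

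If $(u_k)$ does not concentrate, then $\inf_k\inf_{T\ge M}d_k(T)\to\infty$ as $M\to\infty$, because each individual $d_k$ has bounded sublevel sets. In that case (14) gives
$$\lim_{M\to\infty}\ \sup_k\int_{\{|u_k|>M\}}F(u_k)\,d\mu=0.\tag{15}$$
If $F$ is subcritical, (14) implies (15) for every such sequence.

## 4. Maximizing sequences do not concentrate

**Proposition 6.** *If $F$ is critical, no maximizing sequence concentrates.*

Note that $0<S<\infty$. Suppose, for a contradiction, that $J(u_k)\to S$, $T_k\to\infty$ and $d_k(x_k,T_k)\le\lambda$. Put
$$r_k=e^{-T_k},\qquad v_k=T_k^{1/p}u_k.$$
Below, $L$ is a large parameter, and $k\to\infty$ is always taken with $L$ fixed. Constants may depend on $\lambda$, but not on $k$ or $L$.

### Step 1. Localization

Let $U_{k,L}=\{x:|x-x_k|<e^Lr_k,\ \big||v_k(x)|-T_k\big|\le L\}$. We claim that, for large $L$,
$$S\le\liminf_{k\to\infty}\ r_k^{-\sigma}\int_{U_{k,L}}e^{\sigma q(|v_k|-T_k)}d\mu+Ce^{-cL}.\tag{16}$$

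By Lemma 5(b) there is $c_0>0$ such that, for large $L$ and $T_k\ge L$,
$$d_k(x,T_k)\ge c_0L\qquad\text{whenever }x\in\Omega,\ |x-x_k|\ge e^Lr_k.$$
Put $M=\min\{1,c_0/4\}L$ and split $J(u_k)$ into three parts.

*The set $\{|u_k|^q\le M\}$.* If $\Omega$ is unbounded, (10) gives $\|v_k\|_p\le C$. If $\Omega$ is bounded, (4) and (11) give $\|v_k\|_1\le C\|\nabla^mv_k\|_1\le C$. So $u_k\to0$ in $L^p$ or in $L^1$, respectively. This part therefore tends to $0$, by bounded convergence on bounded sets and, in the unbounded case, by $F(s)=O(|s|^p)$.

*The set $\{|u_k|^q\in I\}$, where $I=\{s>M:|s-T_k|\ge M\}$.* For large $L$ and $k$, Lemma 5(a) gives $d_k\ge cM$ on $I^*$. By (14), this part is at most $Ce^{-cL}$.

*The set $\{||u_k|^q-T_k|<M\}$.* Here $||v_k|-T_k|\le M$, because $|v_k|/T_k=(|u_k|^q/T_k)^{1/q}$. Also, uniformly on this set as $k\to\infty$,
$$F(u_k)=(1+o(1))\,r_k^{-\sigma}e^{\sigma q(|v_k|-T_k)}.$$
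At points of this set outside $U_{k,L}$, Lemma 4 forces $Z\ge c_0L/2-M-C\ge c_0L/8$. By Lemma 4 and (3), these points have $\mu$-measure at most $Cr_k^\sigma e^{-cL^q}$. Since $q>1$, they contribute at most $Ce^{\sigma qL-cL^q}\le Ce^{-L}$.

This proves (16).

### Step 2. The centre

*In setting (S) we may take $x_k=0$.* If $|x_k|/r_k\to\infty$ along a subsequence, then
$$\mu(U_{k,L})\le C(e^Lr_k)^N|x_k|^{-N\beta}=o(r_k^\sigma),$$
and (16) gives $S=0$, which is false. Hence $|x_k|\le Cr_k$. For large $k$, the function $W=|K_{T_k}(\cdot-x_k)-K_{T_k}|$ then satisfies
$$W(y)\le Cr_k(r_k+|y|)^{m-N-1}+C1_{\{1/2\le|y|\le2\}}.$$
Thus $\|W\|_q\le C$ and $\int W(y)(r_k+|y|)^{-m}dy\le C$. By (11), $|\nabla^mv_k|\le C(r_k+|y|)^{-m}+g$ with $\|g\|_p\le C$. Therefore
$$|\ell_{x_k,T_k}(v_k)-\ell_{0,T_k}(v_k)|\le C.$$
So we may replace $x_k$ by $0$ after enlarging $\lambda$, and Step 1 applies to this centre.

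*In setting (R), $\rho_k=\operatorname{dist}(x_k,\partial\Omega)$ is bounded below.* The density condition provides $\varepsilon_0>0$ such that, for $2\rho_k\le s\le1$, the annulus $\{\varepsilon_0s<|x-x_k|<s\}$ meets $\mathbb R^N\setminus\Omega$ in measure at least $cs^N$. On that intersection $\nabla^mv_k=0$. If also $\varepsilon_0s\ge r_k$, the annulus therefore contributes at least a fixed $c>0$ to $\mathcal D_{x_k,T_k}(\pm v_k)$. By (10), the number of disjoint annuli of this kind is bounded. As $r_k\to0$, this bounds $\rho_k$ below.

In all three settings we now have $B(x_k,\rho)\subset\Omega$ for a fixed $\rho>0$. Translate $x_k$ to $0$, together with $\Omega$ and $V$. This does not change $\mu$, $S$ or any constant. Change the sign of $u_k$ so that $\ell_{0,T_k}(v_k)\ge0$, and set
$$\psi_k(y)=v_k(r_ky)-T_k.$$
By (10), (12) and (6),
$$\mathcal D_{0,T_k}(v_k)+|\Lambda(v_k)|+|\Lambda(\psi_k)|\le C.\tag{17}$$

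### Step 3. Estimates on the neck

In Steps 3 and 4 write $v=v_k$ and $T=T_k$. Let $t_*$ be a smooth function of $t$ that equals $t$ on $[-1,T]$ and is constant on each of $(-\infty,-2]$ and $[T+1,\infty)$. Choose it with derivatives bounded independently of $T$.

Put $h=v-t_*$. Let $\bar h$ be the spherical mean of $h$, regarded also as a function of $t$. Set
$$d\nu=|x|^{-N}dx,\qquad P=\max\{2,p\},\qquad\mathcal Y=L^p(\nu)+L^P(\nu).$$
With $D^i$ denoting the full tensor of $i$-th derivatives, define
$$w=|x|^m|\nabla^mh|+|x||\nabla h|+\sum_{i=1}^{m-1}|x|^i|D^ih|+\sum_{i=0}^{m-1}|x|^i|D^i(h-\bar h)|.$$
We claim that
$$\|w\|_{\mathcal Y}\le C.\tag{18}$$

Let $f_0=|x|^m|\nabla^mv-\xi_T|$. By (7) and (17), $\int\min\{f_0^p,f_0^P\}\,d\nu\le C$. Splitting according to whether $f_0>1$ shows that $\|f_0\|_{\mathcal Y}\le C$. The function $|x|^m|\nabla^mt_*-\xi_T|$ is bounded and is supported in a set of bounded $\nu$-measure. Hence $f=|x|^m|\nabla^mh|$ satisfies $\|f\|_{\mathcal Y}\le C$.

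Up to an additive constant, $h$ belongs to $C_c^\infty(\mathbb R^N)$. So (4) gives
$$|h-\bar h|(x)\le\int k_0(x,y)f(y)\,d\nu(y),\qquad|x|^i|D^ih(x)|\le C\int k_i(x,y)f(y)\,d\nu(y)$$
for $1\le i\le m-1$, where
$$k_0=|y|^{N-m}\operatorname*{avg}_{|x'|=|x|}|K(y-x)-K(y-x')|,\qquad k_i=|x|^i|y|^{N-m}|x-y|^{m-i-N}.$$
Each kernel is $O(|x|/|y|)$ for $|y|\ge2|x|$ and $O(|y|/|x|)$ for $|y|\le|x|/2$. In the remaining region it is bounded by $C(|x-y|/|x|)^{1-N}$ plus the spherical mean in $x$ of that function.

The $\nu$-integral of each kernel in either variable is therefore uniformly bounded. By Schur's test, the corresponding operators are bounded on every $L^s(\nu)$, and hence on $\mathcal Y$. Finally, $|D^i\bar h|$ is at most the spherical mean of $|D^ih|$, and taking spherical means is a contraction on $L^s(\nu)$. This proves (18).

Since $|\bar h'(t)|$ is at most the spherical mean of $|x||\nabla h|$, (18) and Hölder's inequality give
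$$|\bar h(s)-\bar h(s')|\le C(1+|s-s'|)^{1-1/P}.$$
Together with (5), (18) and $\Lambda(1)=1$, this yields $|\Lambda(h(e^{-s}\cdot))-\bar h(s)|\le C$ for all $s$. On $\{1\le|y|\le2\}$ we have $h=v-t$ and $h(r_k\cdot)=\psi_k-t$. So (17) gives $|\bar h(0)|+|\bar h(T)|\le C$. Consequently,
$$|\bar h(s)|\le C\big(1+\min\{|s|,|T-s|\}\big)^{1-1/P}.\tag{19}$$

By (18) and (19), the sequence $\psi_k$ is bounded in $W^{1,1}_{\rm loc}(\mathbb R^N\setminus\{0\})$. Passing to a subsequence, $\psi_k\to\psi$ almost everywhere, with $\psi$ finite. Put
$$A_L=\{y:|y|<e^L,\ |\psi(y)|\le L\},\qquad I_L=\int_{A_L}e^{\sigma q\psi}d\mu.$$
Substitute $x=r_ky$ in (16). The resulting integrands are bounded by $e^{\sigma qL}1_{\{|y|<e^L\}}$, and $|v_k(r_ky)|-T_k\to\psi(y)$ almost everywhere. The reverse Fatou lemma gives
$$S\le I_L+Ce^{-cL}.\tag{20}$$

### Step 4. Shortening the neck

Let $\vartheta=\min\{p-1,2/p\}>0$.

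**Claim.** *For large $L$ and $T=T_k>5L$, there are $\tilde v\in C_c^\infty(\Omega)$ and a number $\delta_k$ with $|\delta_k|\le CL^{1-1/P}$ such that*
$$\tilde v(e^{-5L}y)=5L+\delta_k+\psi_k(y)\qquad(|y|\le e^L),\tag{21}$$
$$E(\tilde v)\le5L+p\delta_k+\varepsilon_L,\qquad\text{where }\varepsilon_L=CL^{-1-\vartheta}.\tag{22}$$

*Flattening.* Choose a smooth function $\eta(t)\in[0,1]$ that vanishes outside $(L,T-L)$, equals $1$ on $[2L,T-2L]$, and satisfies $|\eta^{(j)}|\le C/L$ for $1\le j\le m$. Fix an integer $n\ge mP$ and put $\zeta=\eta^n$. Define
$$\hat h=(1-\zeta)h+\int_{-\infty}^t\zeta'(s)\bar h(s)\,ds,\qquad\hat v=t_*+\hat h,\qquad\delta_k=\int_{\mathbb R}\zeta'\bar h\,ds.$$
The bound on $\delta_k$ follows from (19). By construction,

- $\hat v=v$ for $t\le L$;
- $\hat v=t+\text{const}$ for $2L\le t\le T-2L$;
- $\hat v=v+\delta_k$ for $t\ge T-L$.

We have $\nabla\hat h=(1-\zeta)\nabla h-(h-\bar h)\nabla\zeta$, and $|D^j\zeta|\le CL^{-1}\eta^{n-m}|x|^{-j}$ for $1\le j\le m$. Differentiating $m-1$ more times gives
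$$\nabla^m\hat h=(1-\zeta)\nabla^mh+R,\qquad|x|^m|R|\le CL^{-1}\eta^{n-m}w\,1_\Sigma,$$
where $\Sigma=\{L\le t\le2L\}\cup\{T-2L\le t\le T-L\}$. Note that $\nu(\Sigma)=2\omega L$.

Where $\zeta=0$ we have $\nabla^m\hat v=\nabla^mv$. Where $\zeta>0$ we have $\xi_T=\xi$ and
$$\nabla^m\hat v=(1-\zeta)\nabla^mv+\zeta\,(\xi+R/\zeta).$$
The function $\varphi(s)=(1+s)^{p-2}s^2$ is increasing and satisfies $\varphi(As)\le A^P\varphi(s)$ for $A\ge1$. So, by (7) and $n\ge mP$,
$$\zeta\,\mathcal B(\xi+R/\zeta,\xi)\le C|x|^{-N}\eta^n\varphi(\eta^{-m}w/L)1_\Sigma\le C|x|^{-N}\varphi(w/L)1_\Sigma.$$
Convexity of $\mathcal B$ in its first variable now gives
$$\int\mathcal B(\nabla^m\hat v,\xi_T)\le\int\mathcal B(\nabla^mv,\xi_T)+C\int_\Sigma\varphi(w/L)\,d\nu.\tag{23}$$

We estimate the last integral using (18).

- If $p\le2$, write $w=w_1+w_2$ with $w_1,w_2\ge0$ bounded in $L^p(\nu)$ and $L^2(\nu)$, respectively. Since $\varphi(s)\le\min\{s^p,s^2\}$, the integral is at most $C(L^{-p}+L^{-2})$.
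- If $p>2$, then $\varphi(s)\le C(s^2+s^p)$ and $w$ is bounded in $L^p(\nu)$. By Hölder's inequality, the integral is at most $C(L^{-2}L^{1-2/p}+L^{-p})$.

In both cases it is at most $CL^{-1-\vartheta}$.

*Cutting.* Put $b=T-5L$ and
$$\tilde v(x)=\begin{cases}\hat v(x),&t(x)\le3L,\\ \hat v(e^{-b}x)-b,&t(x)\ge2L.\end{cases}$$
The two formulas agree on the overlap, where both equal $t+\text{const}$. Also $\tilde v=v$ outside $B_{e^{-L}}$, so $\tilde v\in C_c^\infty(\Omega)$ once $e^{-L}<\rho$. Formula (21) follows from $\hat v=v+\delta_k$ for $t\ge T-L$.

Since $mp=N$, the integral of $\mathcal B$ is dilation invariant. Its integrand vanishes on the part that was removed. Hence
$$\int\mathcal B(\nabla^m\tilde v,\xi_{5L})=\int\mathcal B(\nabla^m\hat v,\xi_T).$$
By the Hölder and Sobolev inequalities,
$$\int_{B_{e^{-L}}}V|\tilde v|^p\le Ce^{-NL/2}\|\tilde v\|_{2p}^p\le Ce^{-NL/2}E(\tilde v).$$
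Combining these with (23), we get
$$\mathcal D_{0,5L}(\tilde v)\le\mathcal D_{0,T}(v)+CL^{-1-\vartheta}+Ce^{-NL/2}E(\tilde v).$$

Now apply (9) and (6) to $v$ and to $\tilde v$. Using (21) and $\Lambda(\tilde v)=\Lambda(v)$, we find
$$0\ge E(v)-T=\mathcal D_{0,T}(v)+p\big(\Lambda(\psi_k)-\Lambda(v)\big),$$
$$E(\tilde v)-5L=\mathcal D_{0,5L}(\tilde v)+p\big(\Lambda(\psi_k)+\delta_k-\Lambda(v)\big).$$
Therefore
$$E(\tilde v)\le5L+p\delta_k+CL^{-1-\vartheta}+Ce^{-NL/2}E(\tilde v).$$
Absorbing the last term proves (22).

### Step 5. The gain from convexity

Fix a large $L$ and take a subsequence along which $\delta_k\to\delta$. Put
$$\mathcal T=5L+p\delta+\varepsilon_L,\qquad b_L=(p-1)\delta+\varepsilon_L.$$
As $L\to\infty$ we have $\mathcal T=5L+o(L)$ and $b_L=o(L)$.

By (22), the function $(5L+p\delta_k+\varepsilon_L)^{-1/p}\tilde v$ is admissible. Using (21), (3), $F\ge0$ and Fatou's lemma, we obtain
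$$S\ge e^{-5\sigma L}\int_{A_L}F(G)\,d\mu,\qquad G=\mathcal T^{-1/p}(\mathcal T+\psi-b_L).$$

On $A_L$ we have $|\psi-b_L|\le\mathcal T/2$. For $|s|\le1/2$ we have $(1+s)^q\ge1+qs+cs^2$. Since $q(p-1)=p$, the terms linear in $\delta$ cancel:
$$G^q=\mathcal T\Big(1+\frac{\psi-b_L}{\mathcal T}\Big)^q\ge5L-(q-1)\varepsilon_L+q\psi+\frac cL(\psi-b_L)^2.$$
Also $G^q\ge cL$ on $A_L$, so (2) gives $F(G)\ge(1-o(1/L))e^{\sigma G^q}$ uniformly there. Since $\varepsilon_L=o(1/L)$ and $S<\infty$, it follows that
$$I_L+\frac cLQ_L\le S+o(1/L),\qquad\text{where }Q_L=\min_{b\in\mathbb R}\int_{A_L}(\psi-b)^2e^{\sigma q\psi}d\mu.\tag{24}$$

Comparing (24) with (20) shows that $Q_L\to0$ as $L\to\infty$. But $Q_L$ is nonnegative and nondecreasing in $L$, so $Q_L=0$ for all $L$. The sets $A_L$ exhaust $\mathbb R^N$ up to a null set. Hence $\psi$ equals a finite constant $\mu$-almost everywhere.

Since $\mu(\mathbb R^N)=\infty$, this forces $I_L\to\infty$, contradicting (24). Proposition 6 is proved. ∎

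## 5. Proofs of the theorems

**Proof of Theorem 2.** Finiteness of $S$ was shown in Section 3. Let $(u_k)$ be a maximizing sequence. By Section 3 and Proposition 6, it satisfies (15). Along a subsequence, $u_k\to u$ weakly and almost everywhere, and $E(u)\le1$.

By (15) and bounded convergence, $\int_{B_R}F(u_k)\,d\mu\to\int_{B_R}F(u)\,d\mu$ for every $R$. If $\Omega$ is unbounded, then $\beta>0$ and
$$\int_{\{|x|>R,\ |u_k|\le M\}}F(u_k)\,d\mu\le C_MR^{-N\beta}\|u_k\|_p^p.$$
Together with (15), this shows that $J(u)=\lim J(u_k)=S$.

If $F$ is strictly increasing on $[0,\infty)$, a maximizer must satisfy $E(u)=1$. The norm $E^{1/p}$ is uniformly convex, so the convergence is strong. ∎

**Proof of Theorem 1.** Since $\lceil p-1\rceil q\ge p$, the function $\Phi(\gamma\alpha_{N,m}|s|^q)$ is $O(|s|^p)$ at $0$. It is critical for $\gamma=1-\beta$ and subcritical for smaller $\gamma$. So the case $\beta>0$ follows from Theorem 2.

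Let $\beta=0$ and $p\ne2$. We are in setting (W), so a maximizing sequence $(u_k)$ again satisfies (15). The function $F(s)/s^p$ is strictly increasing on $(0,\infty)$. Let $c_*$ be its limit at $0$.

*We first show that $S>c_*/(\kappa\tau)$*, using the scaling of Ishiwata [I]. If $p$ is not an integer, then $c_*=0$ and there is nothing to prove. Otherwise $p\ge3$, so $q<p$, and $F(s)\ge c_*|s|^p+c|s|^{p+q}$. Take $z\in C_c^\infty(\mathbb R^N)$ with $\kappa\tau\|z\|_p^p=1$, and put $z_\varepsilon(x)=\varepsilon z(\varepsilon^{1/m}x)$. Then $E(z_\varepsilon)=1+O(\varepsilon^p)$, and for small $\varepsilon$
$$J\big(z_\varepsilon/E(z_\varepsilon)^{1/p}\big)\ge\frac{c_*}{\kappa\tau}+c\varepsilon^q-C\varepsilon^p>\frac{c_*}{\kappa\tau}.$$

*The sequence does not vanish.* Suppose that $\sup_x\|u_k\|_{L^p(B(x,1))}\to0$. Since $(u_k)$ is bounded in $W^{1,p}$, Lions' lemma [Lio, Lemma I.1] gives $u_k\to0$ in $L^{p_1}$ for some $p_1>p$. For $|s|\le M$ we have
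$$F(s)\le(c_*+\varepsilon)|s|^p+C_{\varepsilon,M}|s|^{p_1}.$$
With (15), this gives $S\le c_*/(\kappa\tau)$, a contradiction. After translating and passing to a subsequence, we may therefore assume that $u_k\to u\ne0$ weakly and almost everywhere.

*The sequence does not split.* Let $\varepsilon>0$ be small. By the pigeonhole principle, there are $R>1/\varepsilon$ and a subsequence along which $\|u_k\|^p_{W^{m,p}(B_{R+1}\setminus B_R)}\le\varepsilon$. Multiply $u_k$ by a standard cutoff that is $0$ on $B_R$ and $1$ outside $B_{R+1}$, and call the result $z_k$. By weak lower semicontinuity,
$$\limsup_kE(z_k)\le1-\kappa\int_{B_R}\big(|\nabla^mu|^p+\tau|u|^p\big)+C\varepsilon<1.$$
Monotonicity of $F(s)/s^p$ gives $J(z_k)\le S\,E(z_k)$ for large $k$. By (15), $\int_{B_{R+1}}F(u_k)\to\int_{B_{R+1}}F(u)$. Letting $k\to\infty$ and then $\varepsilon\to0$, we obtain
$$S\le J(u)+S(1-E(u)),\qquad\text{that is,}\qquad J(u)\ge S\,E(u).$$
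If $E(u)<1$, strict monotonicity would give $J(u/E(u)^{1/p})>J(u)/E(u)\ge S$, which is impossible. Hence $E(u)=1$ and $J(u)=S$. The convergence is strong by uniform convexity. ∎

The unweighted whole-space problem with $N=2m$ is not settled here. Proposition 6 excludes concentration in that case too, but the argument against vanishing requires $p\ne2$.
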